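\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\def\eps{\varepsilon}

\begin{document}

\title{A chaotic sea of positive measure in the breathing circle billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A point particle moves freely in a disc of radius $M+\rho(t)$, with $\rho$ periodic, and bounces elastically on the boundary. Chaotic invariant sets are known to exist for some radii of this form, but their construction gives no information on their volume. We prove that the orbits with a positive Lyapunov exponent fill a set of positive Liouville measure, and that the Liouville measure has positive metric entropy. This holds for all large $M$ and every analytic $\rho$ whose second derivative has simple zeros, in particular for a sinusoidal motion of the boundary. For an interval of angular momenta we find an invariant curve below which all but a small fraction of the orbits are hyperbolic, and we compute their exponent to leading order.
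\end{abstract}

\bigskip
\textbf{2020MSC:} 37C83, 37D25, 37A35, 37E40

\section{Introduction}

Billiards with periodically moving walls go back to Ulam's model \cite{ulam} for the acceleration mechanism proposed by Fermi. Numerical experiments on these systems (see for instance \cite{lieb}) show two kinds of motion. Fast particles move regularly. Slow particles wander in a ``chaotic sea'', which appears to have positive volume and in which nearby orbits separate exponentially.

The first half of this picture is well established. If the wall moves smoothly, there are invariant curves at high energy, both in Ulam's model \cite{levi} and in the disc of periodically varying radius, known as the breathing circle billiard \cite{kp}.

The second half has been obtained in a topological sense. Using Aubry--Mather theory, Bonanno and Mar\`o \cite{bm} proved that the breathing circle billiard has invariant measures of positive entropy for a class of radii whose model is
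\begin{equation}\label{sine}
R(t)=M+\delta\sin(2\pi t),\qquad M\text{ large}.
\end{equation}
Lamas and Mar\`o \cite{lm} enlarged this class. These results leave open the possibility that the chaotic orbits have zero volume. The classical examples of billiards with positive Liouville entropy rest on invariant cones \cite{woj}, which are not available here. For fixed smooth strictly convex tables the corresponding question is recorded as open in \cite{dlg}.

In this paper we prove that the chaotic sea has positive volume for the radius \eqref{sine}, for every $\delta\neq0$ and every large $M$. The same holds for an explicit open and dense class of analytic profiles. The system is not perturbed, in contrast with \cite{bt}, and no large value of $M$ is excluded. To our knowledge no result of this kind was known for a bounded billiard with a smoothly moving, smooth, strictly convex boundary.

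The starting point is a choice of the angular momentum $c$. At fixed $c$, the flight time across a disc is maximal for the chords meeting the boundary at $45^\circ$. There the twist vanishes, a situation known to favour invariant curves \cite{dgm}. For $M^{4/3}\ll c\ll M^{3/2}$ such curves do exist, and on most of the region they bound, the map resembles the standard map with the large parameter $M^3/c^2$.

Positive metric entropy for the standard map at large parameters was proved recently by OpenAI \cite{oai}, and with the right order of magnitude by Slijep\v{c}evi\'c \cite{sli}. We take several ideas from these papers: the deficit from maximal growth and its expression by Gromov products, the comparison of two expanding stretches at matched scales, the use of a capped deficit, and a final inequality which is quadratic in the mean deficit. Their theorems do not apply to our map, and we do not use them. Besides the tangential collisions, there is an essential difference. On the torus one iteration spreads a curve over the whole phase space, and this makes the two ends of an expanding stretch almost independent. Our orbits diffuse slowly between two zones without hyperbolicity, to which they return in long correlated series.

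Three further arguments deal with this. First, we exclude cancellations between expanding stretches separated by a long, uncontrolled piece of orbit. This uses analyticity, in the spirit of \cite{yom,bur}, and together with a lemma on paths in trees it gives expansion for all times polynomial in $M$. Second, we show that orbits cross the sea at essentially the diffusive rate. Third, we use the crossing orbits in place of independence to pass from polynomial to infinite times.

Section \ref{sec:state} contains the statements. Section \ref{sec:map} describes the map and its invariant region, and Section \ref{sec:hyp} introduces hyperbolic times. Cancellations are studied in Section \ref{sec:canc}, polynomial times in Section \ref{sec:poly} and crossing orbits in Section \ref{sec:cross}. The main theorems are proved in Section \ref{sec:chaos}. The classical results we need are stated in Appendix \ref{app}.

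\section{Statement of the problem and main results}\label{sec:state}

Let $R$ be smooth, positive and $1$-periodic. In polar coordinates $(r,\vartheta)$, the particle moves freely in $r<R(t)$. At a bounce its tangential velocity is kept and $\dot r$ becomes $-\dot r+2\dot R$. The angular momentum $c$ is constant, and we take $c>0$. Between bounces the gap $x=R-r$ satisfies
\[
\ddot x=\ddot R-c^2/r^3,
\]
and a bounce reverses $\dot x$.

A bounce is described by its time $t\in\TT=\RR/\ZZ$, the relative speed $w=\dot x(t^+)>0$, the angle $\vartheta$ and $c$. The \emph{billiard map} sends a bounce to the next one. It is defined and invertible almost everywhere, and it preserves the \emph{Liouville measure} $w\,dt\,dw\,d\vartheta\,dc$, the flux of the phase volume through the wall. Fixing $c$ and forgetting $\vartheta$ we get the \emph{reduced map} $P_c$, which preserves $\mathbf m=w\,dt\,dw$. Its Lyapunov exponent is $\lambda=\lim\frac1n\log\|DP_c^n\|$.

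\begin{Def}
A function $\rho$ belongs to the class $\mathcal A$ if it is real-analytic and $1$-periodic, and all the zeros of $\ddot\rho$ are simple.
\end{Def}

The class $\mathcal A$ contains $\delta\sin(2\pi t)$ for all $\delta\ne0$. Our main result is the following.

\begin{The}\label{Main1}
Let $\rho\in\mathcal A$ and $R=M+\rho$. For every sufficiently large $M$, the billiard map has a positive Lyapunov exponent on a set of positive Liouville measure. Moreover, there is a bounded invariant set of positive measure on which the normalised Liouville measure has positive metric entropy.
\end{The}

It follows from a more precise result on the reduced maps.

\begin{The}\label{Main2}
Let $\rho\in\mathcal A$, $R=M+\rho$ and $0<\eps<1/200$. For every sufficiently large $M$ and every
\[
c\in\mathcal I_M:=[M^{4/3+\eps},M^{4/3+1/200}],
\]
the map $P_c$ has a homotopically non-trivial invariant curve in $\{(1-\eps)c/M<w<c/M\}$. The region $X_c$ below it is invariant. If $\mathbf m_c$ is the normalised restriction of $\mathbf m$ to $X_c$ and $k=M^3/c^2$, then
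\begin{itemize}
\item[(i)] $|\lambda-\log k|\le\eps\log k$ on a set of $\mathbf m_c$-measure at least $1-\eps$;
\item[(ii)] the metric entropy satisfies $|h_{\mathbf m_c}(P_c)-\log k|\le\eps\log k$.
\end{itemize}
\end{The}

\begin{Rem}
The upper end of $\mathcal I_M$ comes from the estimates of Section \ref{sec:cross}, and we do not expect it to be optimal. We make no claim on ergodicity, nor on the case $c=0$, in which the confining curve used here is absent.
\end{Rem}

\section{The billiard map}\label{sec:map}

Fix $\rho$ and $\eps$, let $c\in\mathcal I_M$, and put $u=c/M$ and $L=M/u=ku$. Then
\begin{equation}\label{range}
k^{1+\eps}\le u\le k^{1.05},\qquad M\le k^4 .
\end{equation}
We use a small number $\alpha>0$, chosen in terms of $\rho$ and $\eps$, and we always assume $M$ large in terms of $\rho,\eps,\alpha$. The letter $C$ denotes positive constants depending only on $\rho$. The letter $B$ denotes positive constants which may also depend on $\alpha$. Both may change from line to line.

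Let $w_0$ be a large constant. For a bounce with $w>w_0$, follow the incoming and the outgoing straight lines, ignoring the wall, to their nearest intersections with the circle $r=M$. Let $\Pi_-(t,w)$ and $\Pi_+(t,w)$ be the corresponding pairs $(q,V)$ of time and radial speed. Near the wall $c^2/r^3=O(1/k)$, so
\[
\Pi_\pm(t,w)=\big(t+O(1/w),\ w\mp\dot\rho(t)+O(1/w)\big).
\]
These estimates hold for $t$ in a fixed complex strip and $w$ in a fixed sector. Both maps carry $\mathbf m$ to the flux $V\,dq\,dV$. We set
\[
y=V/u,\qquad p=Ly^2/2,
\]
and use as coordinates of the bounce the values $(q,p)$ given by $\Pi_-$. For $w<w_0$ we use instead $q=t$ and $p=k(w^2-w_0^2)/(2u)<0$. In these coordinates $\mathbf m$ is a multiple of $dq\,dp$. We write $F$ for the resulting expression of $P_c$, and lift it to the plane when needed.

The time needed to cross the disc $r\le M$ is $2MV/(u^2+V^2)$. Hence for $k^{-1/2}\le y\le2$ we have $F=S\circ G$, where $G=\Pi_+\circ\Pi_-^{-1}$ and
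\begin{equation}\label{shear}
S(q,p)=\Big(q+\frac{2Ly}{1+y^2},\,p\Big),\qquad DS=\begin{pmatrix}1&\beta\\0&1\end{pmatrix},\qquad \beta=\frac{2(1-y^2)}{y(1+y^2)^2}.
\end{equation}
The map $G$ changes $q$ by $O(1/V)$ and $V$ by $-2\dot\rho(q)+O(1/V)$. By Cauchy's estimates,
\begin{equation}\label{kick}
DG=\begin{pmatrix}1&0\\-2ky\ddot\rho(q)&1\end{pmatrix}+\begin{pmatrix}O(1/V)&O(1/V)\\O(k/u)&O(1/V)\end{pmatrix}.
\end{equation}

\begin{Pro}\label{barrier}
The map $F$ has an analytic invariant curve in $\{1<\sqrt L\,(1-y)<2\}$, and the region $X$ below it is invariant.
\end{Pro}
\begin{proof}
Put $Y=\sqrt L(1-y)$. Then $2Ly/(1+y^2)=L-Y^2/(1+y^2)$, and $G$ changes $Y$ by $O(\sqrt L/u)=O(\sqrt{k/u})=o(1)$. On a fixed complex neighbourhood of $\TT\times[1,2]$ the map is therefore
\[
(q,Y)\mapsto(q+L-Y^2/2+o(1),\ Y+o(1)).
\]
It has the intersection property, since $F$ preserves area and the area below any curve is finite. Theorem \ref{moser} gives the curve. The two sides of the curve are locally preserved and $w$ changes by $O(1)$ at each bounce, so $X$ is invariant.
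\end{proof}

Since $u/\sqrt L\to\infty$, the curve lies where Theorem \ref{Main2} requires. We denote by $\PP$ the normalised area on $X$ and by $\EE$ the expectation. On the strip
\[
\cS=\{k^{-\alpha}\le y\le1-k^{-\alpha}\}
\]
we have $k^{-\alpha}/C\le\beta\le2k^\alpha$ and $y\beta\le2$. We fix $K=Ck$ so that $\|DF\|\le K$ on a complex neighbourhood of fixed width of $\{k^{-1/2}\le y\le2\}$. The rest of $X$, which includes the tangential collisions, is controlled by a cost function.

\begin{Lem}\label{cost}
There is a function $\nu\ge0$ on $X$ with the following properties.
\begin{itemize}
\item[(i)] $F$ and $F^{-1}$ extend holomorphically to the balls of radius $K^{-2\alpha-\nu(z)}$ about $z$ and $Fz$ respectively, with derivatives bounded by $K^{1+\nu(z)}$.
\item[(ii)] $\nu\ge1$ outside $\cS$, and $\nu=0$ for $2k^{-\alpha}\le y\le1-2k^{-\alpha}$.
\item[(iii)] $|\nu(z')-\nu(z)|\le\alpha$ if $|z'-z|$ or $|Fz'-Fz|$ is at most $\frac12K^{-2\alpha-2\nu(z)}$.
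\item[(iv)] $\PP(\nu>s)\le K^{C-s/C}$ for all $s$, and $\EE(\nu+\nu^2)\le Ck^{-\alpha}$.
\end{itemize}
\end{Lem}
\begin{proof}
Let $\varrho(z)$ be the supremum of the $r\le1/K$ such that $F$ and $F^{-1}$ extend to the balls of radius $r$ about $z$ and $Fz$ with derivatives bounded by $1/r$. Put $\nu=\psi\log_K(1/\varrho)$, where $\psi$ is $1$ outside $\cS$, vanishes on the smaller strip in (ii), and is linear in $y$ in between. On $\cS$ we have $\varrho=1/K$, and (i), (iii) follow from \eqref{shear} and \eqref{kick}. Outside $\cS$ they follow from the definition, since the displacement in (iii) changes $\varrho$ by at most a bounded factor.

For (iv), let $\omega$ be the least of the following numbers: $1$, the minimum of $\max(x,|\dot x|)$ along the closed flight, and the distances from $w_0$ of the two values of $w$. In $X$ we have $r\ge M/3$, hence $|\ddot x|\le C$, and flights last at most $CM$. The zeros of $x$ at the ends have slope at least $\omega$, and its interior local minima are at least $\omega$. The implicit function theorem gives $\varrho\ge(\omega/M)^C$.

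If $\omega<\delta$, then either one value of $w$ is within $C\delta$ of $\{0,w_0\}$, or the flight spends a time $\delta$ in $\{x,|\dot x|\le C\delta\}$. This set has volume $O(\delta^2)$ for $dt\,dx\,d\dot x$, which is the suspension of $\mathbf m$. Thus $\PP(\omega<\delta)\le C\delta$. This gives the tail bound, and the moment bound follows because $\PP(\nu>0)\le Ck^{-\alpha}$.
\end{proof}

\section{Hyperbolic times}\label{sec:hyp}

Write $z_i=F^iz$ and $T_{i,j}=DF^{j-i}(z_i)$. A \emph{solution} is a sequence of vectors $v_i=T_{0,i}v_0$. The determinant $v_i\wedge e_i$ of two solutions does not depend on $i$. Put $g(i,j)=\log_K\|T_{i,j}\|$. Up to the factor $2\log K$, this is the distance between two points of a sequence in the hyperbolic plane. Hence the Gromov products $(a|b)_i=\frac12(g(i,a)+g(i,b)-g(a,b))\ge0$ satisfy
\begin{equation}\label{gromov}
(a|b)_i\ge\min\{(a|j)_i,(j|b)_i\}-1 .
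\end{equation}
For $i\le j$ let $\nu(i,j)=\sum_{i\le l<j}\nu(z_l)$. Adapting \cite{oai,sli}, we define the \emph{deficit} and its mean by
\[
D(i,j)=j-i+2\nu(i,j)-g(i,j),\qquad \bar D_n=\EE D(0,n)/n .
\]
Since $g(i,j)\le j-i+\nu(i,j)$, for $i\le j\le b$ we have
\begin{gather}
\nu(i,j)\le D(i,j),\qquad |g(i,j)-(j-i)|\le D(i,j),\label{basic}\\
D(i,b)=D(i,j)+D(j,b)+2(i|b)_j,\qquad (j|b)_i\ge j-i-D(i,b).\label{add}
\end{gather}
In particular $D$ increases with the interval, and $\bar D_n\le\bar D_{2n}$. All statements of this section have versions in reversed time, which we use freely. The next notion is a variant of that of \cite{abv}.

\begin{Def}
Let $\alpha\le\kappa\le1/100$, $s\ge0$ and $\sigma_i=\kappa(n-i)+s$. We say that $n$ is a \emph{$(\kappa,s)$-hyperbolic time} for a solution $v$ if
\[
\nu(i,n)\le\sigma_i\quad\text{and}\quad|v_i|\le K^{-(n-i)+\sigma_i}|v_n|\qquad(0\le i<n).
\]
\end{Def}

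For example, $n$ is $(\kappa,0)$-hyperbolic if the numbers
\begin{equation}\label{xi}
\xi_i=1+2\nu(z_i)-\log_K(|v_{i+1}|/|v_i|)\ \ge\ \nu(z_i)
\end{equation}
have average at most $\kappa$ on every interval $[i,n)$. We fix a small absolute constant $\kappa_0>0$.

\begin{Lem}\label{linear}
Let $\kappa\le10^{-3}$. If $D(i,n)\le\sigma_i$ for $0\le i<n$ and $|v_n|\ge K^{n-\sigma_0}|v_0|$, then $n$ is $(9\kappa,9s)$-hyperbolic for $v$.
\end{Lem}
\begin{proof}
Take $|v_n|=1$, and let $f_i$ be a unit vector most contracted by $T_{n,i}$. Computing the determinants at times $i$ and $0$ gives $|f_i\wedge f_{i-1}|\le K^{-2(n-i)+3\sigma_{i-1}}$ and $|v_n\wedge f_0|\le K^{-2n+2\sigma_0}$. Summing, $|v_n\wedge f_i|\le CK^{-2(n-i)+3\sigma_{i-1}}$. Now use $|v_i|\le\|T_{n,i}\|^{-1}+\|T_{n,i}\|\,|v_n\wedge f_i|$.
\end{proof}

\begin{Lem}\label{chart}
Let $n$ be $(\kappa,s)$-hyperbolic for $v$, with $|v_n|=1$, and put $r=K^{1-10(\kappa+s)}$. Let $\gamma$ be a real curve, holomorphic for $|x|\le r$, with $|\gamma(x)-z_0-xv_0|\le K^{-2n-1+\sigma_0}|x|^2$. Then the curves $\gamma_i=F^i\circ\gamma$, $i\le n$, are holomorphic there, and
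\[
|\gamma_i'(x)-v_i|\le|v_i|\,|x|/r\qquad(|x|\le r/2).
\]
For real $x$ and $i<n$ we also have $|\nu(\gamma_i(x))-\nu(z_i)|\le\alpha$.
\end{Lem}
\begin{proof}
We prove by induction that
\[
|\gamma_i(x)-z_i-xv_i|\le K^{-2(n-i)-1+7\sigma_{i-1}}|x|^2 .
\]
If this holds for $l<i$, then $|\gamma_l-z_l|\le2|x|K^{-(n-l)+\sigma_l}$, which is below the radii in Lemma \ref{cost}(i) and (iii). The nonlinear term of step $l$ is at most $CK^{1+2\alpha+2\nu(z_l)}|\gamma_l-z_l|^2$. Transporting these terms and the initial error to time $i$, we get the bound
\[
K^{i-2n-1+2\sigma_0}|x|^2+C\sum_{l<i}K^{(i-l)-2(n-l)+4\sigma_l+2\alpha}|x|^2 .
\]
The sum is dominated by its last term, and the induction closes. The bound on $\gamma_i'$ follows from Cauchy's estimate and $|v_i|\ge K^{-(n-i)-\sigma_i}$.
\end{proof}

The first rows of $DG^{\pm1}$ are bounded. Therefore, if $z_i\in\cS$,
\begin{equation}\label{slopes}
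|dq(v_{i+1})-\beta\,dp(v_{i+1})|\le C|v_i|,\qquad|dq(v_i)|\le Ck^\alpha|v_{i+1}| .
\end{equation}
So for $s=0$ the arc $\gamma_n$ has slope $dp/dq=(1+O(K^{-0.9}))/\beta$. In reversed time the corresponding arc has $|dq/dp|\le K^{-0.9}$.

\begin{Rem}\label{leaves}
Suppose that $D(0,i)\le\kappa i+s$ for $i\le n$, and that $|T_{n,0}v|\ge K^{n-\kappa n-s}$ for a fixed unit vector $v$. By the two lemmas, the preimage of the line through $z_n$ with direction $v$ contains an arc of length $K^{1-C(\kappa+s)}$ on each side of $z_0$. We call it a \emph{stable leaf}, and define \emph{unstable leaves} in the same way. For fixed $n$ and $v$ the leaves are integral curves of the divergence-free field $v_0=T_{n,0}v$. Hence they do not cross, and the holonomy between two transversals with tangent vectors $e,e'$ has Jacobian $|v_0\wedge e|/|v_0'\wedge e'|$. Here $v_0,v_0'$ are the values at the two ends, and Lemma \ref{chart} compares them.
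\end{Rem}

\section{Cancellations}\label{sec:canc}

We show that two expanding stretches almost never cancel, even when a much longer piece of orbit lies between them. For adjacent stretches of the standard map this is the cancellation estimate of \cite{oai}, whose matching of scales is used in Step 3 below. Put $n_0=k^{\alpha/4}$.

\begin{Pro}\label{canc}
There is $\eta_0>0$, depending only on $\rho$, such that for $n\ge n_0$ the following event $\mathcal C_n$ has probability at most $\exp(-n^{0.01})$. There are integers $-n\le a\le m\le b\le n$ and $n^{0.9}\le\ell\le n$, and a number $x$, such that
\begin{gather*}
g(m,i)\le x\quad(a\le i\le b),\qquad g(m,b+\ell)\ge x+(1-\eta_0)\ell,\\
\max\{\nu(a-\ell,a),\ \nu(b,b+\ell),\ g(a-\ell,b+\ell)\}\le\eta_0\ell .
\end{gather*}
\end{Pro}

\begin{proof}
By Lemma \ref{cost}(iv) we may assume $\nu(z_i)\le n^{0.05}$ for $|i|\le2n$. After rounding $x$ up to an integer there are polynomially many choices of the parameters. Fix them, and shift time so that $m=0$. One of the two coordinate vectors $v_0$ satisfies $|v_{b+\ell}|\ge\|T_{0,b+\ell}\|/2$. Fix it, and fix a line in its direction with parameter $\theta$. Let $E$ be the set of $\theta$ at which all these conditions hold. It suffices to prove $|E|\le\exp(-n^{0.02})$.

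\medskip\noindent\emph{Step 1: the central piece.}
Discard the points of $E$ which are centres of an interval of length at most $1$ in which $E$ has density less than $\exp(-n^{0.05})$. By the covering lemma on the line they have measure at most $CL\exp(-n^{0.05})$. Let $\theta_0$ be a remaining point. All discs below are centred at $\theta_0$, and all radii are computed from the orbit of $\theta_0$.

Let $f$ be holomorphic on a disc of radius $r\le1$, with $|f|\le K^{n^{1.1}}\Lambda$ there and $|f|\le\Lambda$ at the points of $E$. Then
\begin{equation}\label{remezstep}
|f|\le K^{n^{0.7}}\Lambda\quad\text{on the disc of radius }rK^{-\sqrt n}.
\end{equation}
Indeed, on the smaller disc $f$ is within $\Lambda$ of its Taylor polynomial of degree $\lceil n^{0.6}\rceil$, to which Theorem \ref{remez} applies.

Start from the disc of radius $K^{-x-n^{0.85}}$. If the image of the current disc has diameter at most $K^{-n^{0.84}}$, Lemma \ref{cost}(i) allows $n^{3/4}$ more iterations, during which the diameter stays below $1$. On $E$ we have $|v_i|\le K^x$ for $a\le i\le b$. So \eqref{remezstep}, applied to the components of $v_i$, restores the bound $K^{-n^{0.84}}$ on a disc smaller by a factor $2K^{\sqrt n}$. We repeat this $O(n^{1/4})$ times in each direction of time. It follows that all the $z_i(\theta)$, $a\le i\le b$, are holomorphic with oscillation at most $1$ on the disc of radius $K^{-x-2n^{0.85}}$.

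\medskip\noindent\emph{Step 2: the wings.}
Call $[b,b+\ell]$ and $[a-\ell,a]$ the \emph{wings}, and run the second in reversed time. On $E$ the numbers \eqref{xi} have sum at most $C\eta_0\ell$ on each wing. At the $l$-th point of a wing, $\log_K|v|=x+l+O(\eta_0\ell)$.

A time in the middle third of a wing is \emph{clean} if $\xi$ has average at most $\kappa_0$ on every subinterval of the wing containing that time, possibly as an endpoint. By the maximal inequality, all but $C\eta_0\ell$ times of the middle third are clean. The number of possible sets of clean times is at most $e^{\delta\ell}$, where $\delta\to0$ as $\eta_0\to0$. Fix one such set, and let $E'$ consist of the undiscarded points which have it. Let $\theta_0\in E'$.

Let $j>b$ be clean and $b\le i<j$. Counted from $b$, the time $i+1$ is $(\kappa_0,\kappa_0(j-i-1))$-hyperbolic. Since $j-b\ge\ell/3$, Step 1 provides the hypothesis of Lemma \ref{chart} when $\eta_0\ll\kappa_0$. Hence
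\begin{equation}\label{discs}
v_i,\ v_{i+1}\text{ have relative variation }O(K^{-1/200})\text{ on the disc of radius }K^{0.99(j-i)}/|v_j| .
\end{equation}
The same holds on the other wing.

Let $e$ be the solution with $e_0$ a constant coordinate vector, up to sign, and $v_0\wedge e_0=1$. For a covector $l_i$ at time $i$ put $\mu_i=l_i(e_i)/l_i(v_i)$. Then
\begin{equation}\label{mu}
\mu_j-\mu_i=\frac{\det(l_i,\ l_jT_{i,j})}{l_i(v_i)\,l_j(v_j)} .
\end{equation}
Unless stated otherwise, $l_i$ is the coordinate in which $v_i$ is largest, so that $|\mu_j-\mu_i|\le C\|T_{i,j}\|/(|v_i||v_j|)$. On $E$ this gives $|\mu_{b+\ell}-\mu_{a-\ell}|\le K^{-2x-2\ell+C\eta_0\ell}$. Adding the increments along the wings, $|\mu_b-\mu_a|\le K^{-2x+C\eta_0\ell}$ on $E$. With the covectors frozen at $\theta_0$, Step 1 and \eqref{remezstep} extend the last bound, with a larger $C$, to a disc of radius $K^{-x-C\eta_0\ell}$.

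\medskip\noindent\emph{Step 3: matched scales.}
On each wing, consider the intervals of radius $0.29$ about the numbers $\log_K|v_j|$, $j$ clean. They are disjoint, and both families lie in one interval of length $\ell/3+C\eta_0\ell$. So the two families overlap in measure at least $\ell/20$. This gives at least $\ell/20$ pairs of clean times $j_-<a$, $j_+>b$ for which $|v_{j_+}|$ and $|v_{j_-}|$ differ by a factor at most $K^{0.58}$. Fix such a pair, and put
\[
Q_+=q(z_{j_+}),\qquad Q_-=q(S^{-1}z_{j_-}).
\]
By \eqref{slopes}, $|\partial_\theta Q_\pm|$ equals $|v_{j_\pm}|$ up to a factor $K^{2\alpha}$. The two signs play the same role below, so assume that $t=|\partial_\theta Q_+(\theta_0)|$ is the larger of the two derivatives. We use the variable $\zeta=t(\theta-\theta_0)$. Then $|Q_+'(0)|=1$ and $\omega:=|Q_-'(0)|\in[K^{-0.6},1]$. By \eqref{discs}, for $|\zeta|\le20$,
\begin{equation}\label{affine}
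Q_\pm''/Q_\pm'=O(K^{-0.98}),\qquad Q_\pm'''/Q_\pm'=O(K^{-1.96}).
\end{equation}
Let $I$ be the dyadic $\theta$-interval containing $\theta_0$ whose $\zeta$-length is in $[5,10)$.

Use the covector $dq$ at the times $j_+,j_++1$ and $d(q\circ S^{-1})$ at the times $j_-,j_--1$. We claim that
\begin{equation}\label{poles}
kt^2(\mu_{j_++1}-\mu_{j_--1})=U+\frac1{A_+}+\frac1{A_-},\qquad U:=kt^2(\mu_{j_+}-\mu_{j_-}),
\end{equation}
where, on a complex neighbourhood of $I$ of fixed $\zeta$-width,
\begin{equation}\label{Apm}
A_\pm=-2y_\pm(Q_\pm')^2\big(\ddot\rho(Q_\pm)-\delta_\pm+o(1/k)\big),\qquad\delta_\pm=\frac1{ky_\pm\beta(y_\pm)}\in\Big[\frac1{2k},\,k^{-1+2\alpha}\Big].
\end{equation}
Here $y_\pm$ is the value of $y$ at $z_{j_\pm}(\theta_0)$. Indeed, write $F_{11},F_{12}$ for the first row of $DF$ at $z_{j_+}$. By \eqref{mu}, the reciprocal of $\mu_{j_++1}-\mu_{j_+}$ is $(\partial_\theta Q_+)^2(F_{11}/F_{12}+dp/dq)$. By \eqref{shear}, \eqref{kick} and \eqref{slopes}, the last factor is
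\[
-2ky_+\ddot\rho(Q_+)+2/\beta(y_+)+O(k^{1+C\alpha}/u).
\]
The error is admissible by \eqref{range}, since $\alpha\ll\eps$. On the other wing the map is $S^{-1}G^{-1}$ and the slope is close to $-1/\beta$. The same computation gives the opposite sign for $\mu_{j_--1}-\mu_{j_-}$, as claimed.

Split $U$ into the central term and the increments along the wings. The increment at distance $l$ from $j_\pm$ is bounded by $K^{C+2.01l}$ on a $\zeta$-disc of radius $K^{0.98l}$, by \eqref{discs}. Cauchy's estimate, applied also to the central term of Step 2, gives $|U'''|\le K^C$ for $|\zeta|\le20$.

At every point of $E'\cap I$ the times $j_\pm$ are clean. So $|A_+|$ and $|A_-|/\omega^2$ are at least $K^{-0.01}$ there. Summing \eqref{mu} out to the ends of the wings shows that \eqref{poles} is at most $K^{-1.95}\omega^{-2}$ in absolute value. With $H=UA_+A_-+A_++A_-$ we obtain
\begin{equation}\label{onE}
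|H|\le K^{-1.9},\qquad|U|\le K^{0.02}\omega^{-2}\qquad\text{on }E'\cap I .
\end{equation}

\medskip\noindent\emph{Step 4: the interval $I$ is porous.}
Divide $I$ into about $K^{C'}$ equal dyadic parts, with $C'$ a large constant. We show that a fraction at least $\varpi$ of them miss $E'$, where $\varpi>0$ depends only on $\rho$.

Suppose not. Then $E'\cap I$ contains three well separated points, so $U$ and $H$ are bounded by $K^C$ on the complex neighbourhood of $I$. Thus \eqref{onE} holds, up to a factor $2$, on all the parts which meet $E'$. On $I$ we can approximate $U$ and $H$ within $K^{-3}$ by polynomials of degree $C\log K$. For small $\varpi$, Theorem \ref{remez} gives
\[
|H|\le K^{-1.8},\qquad|U|\le K^{0.1}\omega^{-2}\qquad\text{on all of }I .
\]

At a zero of $A_+$ we have $A_-=H$, so $Q_-$ is within $K^{-0.5}$ of a zero of $\ddot\rho$. Since $|\ddot\rho(Q_-(0))|\ge K^{-0.02}$, this forces $\omega\ge K^{-0.1}$. Then distinct zeros of $A_+$ correspond to distinct zeros of $\ddot\rho$ in $\RR$, and so $\omega\ge1/C$. We can now exchange the signs. Away from the ends of $I$, the zeros of $A_+$ and of $A_-$, all simple, agree up to $K^{-1.7}$. At distance $K^{-1/2}$ from such a zero we have $|A_\pm|\ge K^{-0.6}$, whereas $A_++A_-=H-UA_+A_-=O(K^{-0.8})$. Hence $A_+$ and $A_-$ have opposite signs between consecutive zeros.

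By \eqref{affine}, $\varphi=Q_-\circ Q_+^{-1}$ is a quadratic polynomial up to $o(1/k)$. Up to the same error it sends consecutive solutions of $\ddot\rho=\delta_+$ to consecutive solutions of $\ddot\rho=\delta_-$. The two equations have the same number of solutions per period. Evaluating at three solutions $Q,Q+1,Q+2$, we see that $\varphi$ is an isometry up to $o(1/k)$. Let $J(\delta)$ be the length of $\{\ddot\rho>\delta\}\subset\TT$. The opposite signs give
\[
J(\delta_+)+J(\delta_-)=1+o(1/k).
\]
For large $k$ this is impossible if $J(0)\neq1/2$. It is also impossible if $J(0)=1/2$, because $J'(0)<0$ and $\delta_\pm\ge1/(2k)$. So $I$ is porous.

Among the pairs of Step 3 we can select $\ell/C$ whose intervals $I$ have lengths decreasing by factors at least $2K^{C'}$. Lemma \ref{porous} gives $|E'|\le CL(1-\varpi)^{\ell/C}$. For small $\eta_0$ this outweighs the number $e^{\delta\ell}$ of sets $E'$.
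\end{proof}

\begin{Cor}\label{join}
Outside $\mathcal C_n$, for $-n\le a\le i\le b\le n$,
\[
D(a,b)\le C\big(D(a,i)+D(i,b)+n^{0.9}\big).
\]
In particular $\bar D_{2n}\le C\bar D_n+\alpha$ for $n\ge n_0$.
\end{Cor}
\begin{proof}
Let $\Delta$ be the sum in brackets and $\ell=\lceil10\Delta/\eta_0\rceil$. Suppose that $(a|b)_i\ge2\ell$. Then $[i-\ell,i+\ell]\subset[a,b]$ by \eqref{basic}. By \eqref{add} and \eqref{gromov}, $(i-\ell|i+\ell)_i\ge\ell-\Delta-2$, so $g(i-\ell,i+\ell)\le10\Delta$. This is the event $\mathcal C_n$, with $x=0$ and a central piece reduced to $i$. Hence $(a|b)_i<2\ell$, and \eqref{add} gives the first claim. For the second, the contribution of $\mathcal C_n$ is negligible by Lemma \ref{cost}(iv) and the Cauchy--Schwarz inequality.
\end{proof}

\section{Growth for polynomial times}\label{sec:poly}

Consider the strips
\[
\cW=\{\alpha<y<1-\alpha\},\qquad\cW'=\{\alpha/2<y<1-\alpha/2\}.
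\]
Let $\mathcal U$ be either $X$ or $\cW'$. Denote by $Y_n$ the maximum of $D(i,j)$ over the intervals $[i,j]\subset[0,n]$ during which the orbit stays in $\mathcal U$, with $Y_n=0$ if there is none. Let $d(z)$ be the distance from $q$ to the zeros of $\ddot\rho$, and put $s_0=\lceil\alpha^{-2}\rceil$.

A \emph{standard curve} is a graph over a $q$-interval of length $2$, contained in $\{\alpha/4<y<1-\alpha/4\}$, whose slope is at most twice the maximum of $1/\beta$ on that strip. Where $d\ge k^{-0.6}/2$, the map $F$ stretches $q$ along such a curve by a factor between $kd/B$ and $Bkd$, and the image has slope $(1+o(1))/\beta$. Hence the part where $\delta\le d<2\delta$ is mapped over at most $B(1+k\delta^2)$ unit intervals. Iterating, for $j\le n_0$ and a standard curve close to $\cW'$,
\begin{equation}\label{classes}
\big|\{\delta_i\le d(z_i)<2\delta_i\ (0\le i<j),\ d(z_j)\le\delta\}\big|\le B^{j+1}\delta\prod_{i<j}\Big(\delta_i+\frac1{k\delta_i}\Big),
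\end{equation}
provided $\delta_i\ge k^{-0.6}/2$. Summed over dyadic $\delta_i$, each factor gives $O(1)$. Summed over dyadic $\delta_i\le k^{-\alpha}$, it gives $O(k^{-\alpha})$.

\begin{Lem}\label{short}
There is $C_1$, depending only on $\rho$, such that for $s_0\le n\le n_0$ the quantity $\EE(Y_n/n-C_1\alpha)_+$ is at most $k^{-\alpha/2}$ if $\mathcal U=X$, and at most $k^{-1.15}$ if $\mathcal U=\cW'$.
\end{Lem}
\begin{proof}
With probability $1-Cnk^{-\alpha}$ we have $\nu=0$ and $d\ge k^{-\alpha}$ at all times in $[0,n]$. A horizontal vector then grows by $K^{1-C\alpha}$ at each step. With Lemma \ref{cost}(iv) this settles the case $\mathcal U=X$.

Now consider orbits meeting $\cW'$ during $[0,n]$. They stay close to $\cW'$, because $y$ changes by $O(1/u)$ per step. Put $b_i=F_{12}(z_i)$. The components $t_i=dq(v_i)$ of a solution satisfy
\[
\frac{t_{i+1}}{b_i}+\frac{t_{i-1}}{b_{i-1}}=W_it_i,\qquad W_i=\frac{F_{11}}{F_{12}}(z_i)+\frac1{\beta(y_i)}+O(B/u).
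\]
The function $F_{11}/F_{12}$ is $-2ky\ddot\rho(q)$ plus a holomorphic term bounded by $B$. So $|W_i|\le k^{-0.2}$ has probability at most $Bk^{-1.2}$.

Call $i$ \emph{deep} if $d(z_i)\le k^{-0.6}$. A vertical line is mapped by $F$ onto a union of standard curves, with $dq_1/dp_0$ between $1/B$ and $B$. By \eqref{classes}, the probability that $i$ is deep and the next deep time comes within $s_0$ steps is at most $Bk^{-1.2}$. Again by \eqref{classes}, applied to horizontal circles, the probability that a given stretch of at most $s_0$ times contains no deep time and more than $2/\alpha$ times with $d<k^{-\alpha}$ is at most $Bk^{-2}$.

Exclude all these events, which have total probability at most $Bnk^{-1.2}$. Then $|W_iW_{i+1}|\ge k^{0.2}/B$ for all $i$. By induction, the solution with $t_{-1}=0$ has $|t_{i+1}/t_i|\ge|W_i|/B$. Every block of $s_0$ steps has at most $4/\alpha+1$ times with $d<k^{-\alpha}$. Each of them loses at most $2$ in $\log_K|t_i|$ with respect to unit growth, and every other time loses at most $2\alpha$. Hence $D(0,n)\le C\alpha n$.
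\end{proof}

The next lemma says that a cancellation is at most proportional to the deficit already present at a much smaller scale. The constant does not depend on the ratio of the scales.

\begin{Lem}\label{tree}
There is $\eta_1>0$, depending only on $\rho$, with the following property. Let $n\ge n_0$ and $\ell\in[n^{0.9},2n^{0.9})$ be powers of $2$. Outside $\mathcal C_n$,
\[
Y_n\le Y_{n/2}+Y_{n/2}\circ F^{n/2}+C\ell+C\sum_{0\le l<n/\ell}\big(Y_{4\ell}\circ F^{l\ell}-\eta_1\ell/2\big)_+ .
\]
\end{Lem}
\begin{proof}
Let the orbit be in $\mathcal U$ during $[i,j]$, with $i<n/2<j$. By \eqref{add} we have to bound $(i|j)_{n/2}$. Cut $[i,j]$ into blocks at the multiples of $\ell$. A block is \emph{good} if it has two neighbours of full length and the union of the three has deficit at most $\eta_1\ell$. Otherwise it is \emph{bad}. It suffices to prove
\begin{equation}\label{goal}
(i|j)_{n/2}\le C\sum_{J\text{ bad}}(\ell+\nu(J)).
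\end{equation}

By Theorem \ref{trees}, map the integers of $[i,j]$ to a tree, with distances between $g-C\log n$ and $g$. Along a maximal run of good blocks, the polygon through the block endpoints has sides $\ell+O(\eta_1\ell)$ and backtracks by $O(\eta_1\ell)$ at each vertex. We replace the run by the geodesic joining its ends, travelled at speed $1+O(\eta_1)$, so that each point moves by $O(\eta_1\ell)$. In bad blocks we join consecutive points by geodesics. This gives a continuous path. Its \emph{corners} are the integer times of the bad blocks, endpoints included. We \emph{mark} the bad blocks, and the parts of the runs within length $2\ell$ of a corner. The marked length is bounded by the right side of \eqref{goal}.

A \emph{loop} is a subpath which starts and ends at one point, its root. Its \emph{height} is its greatest distance from the root, and it is \emph{high} if the height is at least $\ell$. Up to $C\ell$, the left side of \eqref{goal} is at most the height of some loop. So it is enough to prove that a high loop of height $h$ and marked length $\Lambda$ satisfies
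\begin{equation}\label{height}
h\le3\Lambda-\ell .
\end{equation}

We use induction on the number of corners. The height is attained at a corner $m$, whose image we call the tip. The \emph{trunk} is the geodesic from the tip to the root, and the \emph{level} of a point is its distance from the tip. The excursions of the loop off the trunk are loops with fewer corners. Those which are not high are entirely marked. Let the high ones have heights $h_l$, marked lengths $\Lambda_l$ and roots at levels $x_l$. Put $\Lambda_0=\Lambda-\sum\Lambda_l$. Since the tip is highest, $x_l\ge h_l\ge\ell$. After time $m$, the path is marked until it first reaches level $\ell$, and enters no high excursion. Hence $\Lambda_0\ge\ell$.

Let $0<x<h-\ell$ be outside all the intervals $[x_l-\ell,x_l+h_l]$. Let $a<m<b$ be the times closest to $m$ at which the level is $x$. They are not in high excursions. Suppose that both are unmarked. Then at time $b$ the path is on the trunk, and it goes on geodesically away from the tip for a length $2\ell$. It stays on the trunk up to level $x+\ell$, since otherwise it would start a high excursion with $x\le x_l\le x+\ell$. The same holds backwards from $a$. Thus the two wings end at the same point. After rounding the times, the conditions of Proposition \ref{canc} hold with $x+C\eta_1\ell$ in place of $x$, if $\eta_1\ll\eta_0$. This is excluded.

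So $a$ or $b$ is marked, and the levels $x$ under consideration have measure at most $\Lambda_0$. By the induction hypothesis,
\[
h\le\ell+\Lambda_0+\sum(h_l+\ell)\le3\Lambda_0-\ell+3\sum\Lambda_l,
\]
which is \eqref{height}.
\end{proof}

\begin{Pro}\label{poly}
Fix $A>0$. For large $M$ we have $\bar D_n\le C\alpha$ for all dyadic $n\le k^A$, with $C$ independent of $A$. Moreover, there is $C_2$, depending only on $\rho$, such that with probability at least $1-k^{-1.1}$ the point $z$ is \emph{regular}, meaning that
\[
D(i,j)\le C_2\alpha(j-i)+s_0
\]
whenever $i\le0\le j$, $j-i\le k^4$ and $z_i,\dots,z_j\in\cW'$.
\end{Pro}
\begin{proof}
For dyadic $n\ge s_0$ put $\theta_n=C_1\alpha$ if $n\le n_0$, and $\theta_n=\theta_{n/2}+Cn^{-0.1}$ otherwise. Then $\theta_n\le2C_1\alpha\le\eta_1/8$. Let $a_n=\EE(Y_n/n-\theta_n)_+$. Lemma \ref{tree} gives, for $n>n_0$,
\[
a_n\le a_{n/2}+Ca_{4\ell}+C\exp(-n^{0.01}/2).
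\]
Hence $a_n^*=k^{-2}+\max_{m\le n}a_m$ satisfies $a_n^*\le C(\log n)\,a^*_{n'}$ with $n'=\max(n_0,n^{0.95})$. A number of steps depending only on $A$ and $\alpha$ leads from $k^A$ to $n_0$. So the bounds of Lemma \ref{short} hold for $a_n$, $n\le k^A$, up to a power of $\log k$. The case $\mathcal U=X$ gives the first claim. For $\mathcal U=\cW'$, Markov's inequality for the variables $Y_n\circ F^{-n/2}$, summed over dyadic $n$, gives the second.
\end{proof}

\section{Crossing orbits}\label{sec:cross}

A \emph{crossing} is a piece of orbit whose first and last points are on opposite sides of $\cW$ and whose other points are in $\cW$. Upward and downward crossings alternate, so they have the same probability $\Phi$ of starting at time $0$. Put $T=\lceil k^3\rceil$. Crossings longer than $T$ contribute at most $1/T$ to $\Phi$. A random walk with steps $1/u$ would give $\Phi\approx u^{-2}$, and we prove almost this lower bound.

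\begin{Pro}\label{flux}
$\Phi\ge K^{-C\alpha}u^{-2}$.
\end{Pro}
\begin{proof}
Let $\tau(z)\ge0$ be the first time at which the orbit is outside $\cW$. For $0\le j\le T$ put $\chi_j(z)=1$ if $\tau\le T-j$ and $z_\tau$ is above $\cW$, and $\chi_j(z)=0$ otherwise. Outside $\cW$ we regard $\chi_j$ as defined on the whole cylinder. Put $\chi_{-1}=0$ and
\[
f_a=|\chi_{a+1}(z_{a+1})-\chi_a(z_a)|\qquad(-1\le a<T).
\]
For $a\geq0$, the sequence $\chi_a(z_a)$ passes from $0$ to $1$ only at the start of an upward crossing. Hence
\begin{equation}\label{changes}
\sum_a\EE f_a^2\le2\Phi T+2 .
\end{equation}
Let $s_1$ be an integer, large in terms of $\alpha$, and $\varsigma=K^{-4s_1}$. Let $\phi_j$ be the convolution of $\chi_j$ with a fixed smooth radial probability density, rescaled to be supported in the disc of radius $\varsigma$. We estimate from both sides
\[
\Delta=\frac1T\sum_{j<T}\EE|\phi_{j+1}\circ F-\phi_j| .
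\]

\medskip\noindent\emph{Upper bound.}
In this part the exponents $B$ do not depend on $s_1$. Averaging over directions, we find a non-horizontal unit vector $v$ such that, with probability $1-k^{-2}$, $|T_{i,j}v|\ge K^{-10}\|T_{i,j}\|$ for all $|i|,|j|\le2T$. Let $\cB$ consist of the points where this fails, the irregular points, and those which come within $K^{-10}$ of $\partial\cW$ at some time in $[-2T,2T]$. Then $\PP(\cB)\le2k^{-1.1}$.

Let $z_j\notin\cB$ be in $\cW$ or have just left it. Let $a<j$ be the last time in $[0,j)$ with $z_a\notin\cW$, or $a=-1$ if there is none. The line through $z_{a-s_1}$ with direction $v$, with parameter $\theta$, gives an unstable leaf of length $K^{-B}$ through $z_j$. All its points have the same sequence of positions relative to $\cW$ during $[a,j]$. So on this leaf $\chi_j=\chi_a(z_a)\pm f_a$, with a fixed sign.

Let $e$ be a unit vector most contracted by $T_{j,j+s_1}$. Its angle with the unstable leaf is at least $K^{-B}$. Indeed, by Lemma \ref{linear} these two directions are contracted on $[j,j+l]$ and, backwards, on $[j-l,j]$ respectively. A smaller angle would contradict regularity on $[j-l,j+l]$, for $l$ a large multiple of $s_0$.

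Now let $z'\notin\cB$ be within $\varsigma K^B$ of $z_j$, with $\chi_j(z')=1$. The direction $v$ at time $\tau(z')+s_1$ gives a stable leaf of length $K^{-B}$ through $z'$, on which $\tau$ and $\chi_j$ are constant. These leaves do not cross one another. Near $z_j$ their directions are within $K^{-s_1}$ of $e$. This is because their tangents are contracted by $K^{B-0.9s_1}$ in $s_1$ steps, while $DF^{s_1}$ varies there by at most $\varsigma K^{2s_1+B}$.

Parametrise the unstable leaf, and the segments orthogonal to $e$, by the coordinate $(z'-z_j)\wedge e$. By Remark \ref{leaves}, the holonomies between them along our stable leaves have Jacobian $1+O(K^{B-s_1})$, and they move the coordinate by $O(\varsigma K^{B-s_1})$. Near $z_j$ the union of the stable leaves differs from $\{\chi_j=1\}$ by a subset of $\cB$. Let $\Theta_r$ be the one-dimensional marginal of our density, rescaled to $[-r,r]$. Fubini's theorem gives
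\begin{equation}\label{average}
\phi_j(z_j)=\chi_a(z_a)\pm(f_a*\Theta_{r_j})(\theta)+\text{error},\qquad\varsigma\le r_j|\partial_\theta z_j|\le\varsigma K^B .
\end{equation}
The error is at most $K^{-2}$ plus a constant times the densities of $\cB$ in the $\varsigma$-disc about $z_j$ and in the image of $[\theta-r_j,\theta+r_j]$. Its expectation is at most $Bk^{-1.1}\log k$. For the second density, fix $a$ and the dyadic size of $r_j|\partial_\theta z_j|$, and use Fubini's theorem on the line together with Lemma \ref{chart}.

Consider the times $j$ with a given value of $a$ and with $z_j,z_{j+1}\notin\cB$. By Lemma \ref{linear}, the intervals with endpoints $\log r_j,\log r_{j+1}$ have length at most $B\log k$ and overlap at most $B$ times. So the sum of the squared increments of the main term of \eqref{average}, including the first one, is at most
\[
\sup_r|f_a*\Theta_r|^2+B\log k\int_0^\infty|r\partial_r(f_a*\Theta_r)|^2\,\frac{dr}r .
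\]
By the maximal theorem and Plancherel's identity on each line, this has expectation at most $B(\log k)\,\EE f_a^2$. Outside $\cW\cup\cB$ we have $\phi_j=\chi_j$. From \eqref{changes} and the Cauchy--Schwarz inequality we conclude that
\begin{equation}\label{upper}
\Delta\le B(\log k)\big(k^{-1.1}+\sqrt{\Phi+1/T}\big).
\end{equation}

\medskip\noindent\emph{Lower bound.}
We use Hopf's argument. Put $m=10s_1$, and choose $j$ so that the functions $\phi^\pm=\phi_{j\pm m}\circ F^{\pm m}$ satisfy $\EE|\phi^+-\phi^-|\le4m\Delta$. Take a horizontal circle of height $p$ in $\{0.8\alpha\le y\le1-0.8\alpha\}$. By \eqref{classes}, at least half of its points have $d(z_i)\ge k^{-\alpha}$ for $0\le i\le m$. Let $\Lambda^+(p)$ be the mean of $\phi^+$ over these points. Define $\Lambda^-(p)$ in the same way, with $\phi^-$ and negative times.

Through the first set of points pass almost vertical stable leaves, which are preimages of vertical lines under $F^m$. Through the second pass unstable leaves of slope close to $1/\beta$, which are images of horizontal lines. All of them extend over a range of heights $2h$ on each side, with $h=K^{1-C\alpha}$. The functions $\phi_j$ have Lipschitz constant $C/\varsigma$. Hence $\phi^+$ and $\phi^-$ are constant up to $K^{-3}$ on the stable and unstable leaves respectively.

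If $|p-p'|\le h$, every unstable leaf from the circle $p'$ winds around the cylinder and meets every stable leaf from the circle $p$ at least $h/B$ times within height $h$ of $p$. By Remark \ref{leaves}, the area at these intersections is comparable, within a factor $B$, to the product of the lengths on the two circles. Therefore
\[
|\Lambda^+(p)-\Lambda^-(p')|\le\frac Bh\int_{\TT\times[p-h,p+h]}|\phi^+-\phi^-|+2K^{-3}.
\]
Both $\Lambda^\pm$ equal $0$ for $y\le0.9\alpha$ and $1$ for $y\ge1-0.9\alpha$. Summing along a chain of circles spaced by $h$, we get $1\le BL\Delta/h+o(1)$. Thus $\Delta\ge K^{-C\alpha}/u$. We compare this with \eqref{upper} and use $u\le k^{1.05}$.
\end{proof}

The crossings are now numerous enough that few of them can be spoiled by irregular points. Divide $\cW$ into equal horizontal \emph{cells} of width about $C/u$ in $y$, so wide that no orbit skips one. A cell is \emph{exceptional} if the first visit to it is irregular for more than a tenth of the upward, or of the downward, crossings of length at most $T$. A point belongs to the interior of at most one crossing. So the number of exceptional cells is at most $Ck^{-1.1}/\Phi=o(u)$. Let $\cE$ be the union of these cells and $X\setminus\cW$. Then $\PP(\cE)\le C\alpha$.

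\begin{Lem}\label{access}
Consider a line with parameter $\theta$ and direction $v_0$. Suppose that at $\theta_0$ the time $j\ge1$ is $(\kappa_0,0)$-hyperbolic and $z_j\notin\cE$. Let $I\ni\theta_0$ be the dyadic interval with $3\le|I|\,|dq(v_j)|<6$. Let $\Gamma$ be a horizontal circle outside $\cE$, at distance at least $1/10$ in $y$ from $z_j$.

Then $I$ contains disjoint intervals, each of length at least $K^{-2T}|I|$ and together of length at least $K^{-B}|I|$, with the following property. Each is mapped by some $F^{j'}$, $j\le j'\le j+2T$, with distortion $1+o(1)$, onto a standard curve which meets $\Gamma$.
\end{Lem}
\begin{proof}
We begin with short moves. Let $\dot\rho$ change sign at $t_*$. Since $\rho\in\mathcal A$, $\ddot\rho(t_*)\ne0$. The image of the part of a standard curve lying over a small fixed neighbourhood of $t_*$ reaches all values of $y$ within $1/(Cu)$ of the initial one. Thus we can pass to a standard curve at any prescribed height within $B/u$ in $y$. This takes a number of steps depending only on $\alpha$ and $\rho$. Each step has $\nu=0$ and expands by a factor between $k/B$ and $K$.

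Next we find long moves. Consider the crossings of length at most $T$ which visit the cell of $z_j$ before that of $\Gamma$. For at least half of them both first visits, at times $i_1<i_2$, are regular. Replace $i_1$ by the last $i\le i_2$ with $D(i_1,i)\ge2C_2\alpha(i-i_1)$, and treat $i_2$ symmetrically. This moves them by at most $B$. By \eqref{add}, the resulting segment, relabelled $[0,n]$, satisfies
\[
D(0,i)\le2C_2\alpha i,\qquad D(i,n)\le2C_2\alpha(n-i)\qquad(0\le i\le n).
\]
The initial points of these segments have probability at least $k^{-3}$. So we can fix $n\le T$ and a horizontal circle on which they have length at least $k^{-7}$.

On such a segment, Lemma \ref{linear} gives a solution for which $n$ is $(C\alpha,0)$-hyperbolic. Its final slope is close to $1/\beta$. By conservation of the determinant, the solution $e$ which is vertical at time $n$ satisfies
\[
|e_i|\ge K^{(1-C\alpha)(n-i)}|e_n| .
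\]
Take the corresponding stable leaf through the initial point. By Lemma \ref{chart} this inequality persists along the leaf, and so does $D(i,n)\le C\alpha(n-i)$.

By Lemma \ref{chart}, $F^jI$ contains a standard curve. Short moves lead from it to a standard curve meeting the circle just chosen. The stable leaves cut the middle part of this curve in a set of length at least $k^{-8}$. At these points the curve is transversal to $e_0$, so its tangent grows by $K^{(1-C\alpha)n}$ in $n$ steps. By Lemma \ref{linear} the end of the segment is a hyperbolic time for it. Concatenating, this time is $(\kappa_0,0)$-hyperbolic for the original line.

Each of these points therefore lies in an interval mapped with bounded distortion onto a standard curve within $B/u$ of $\Gamma$. Select disjoint intervals covering a fixed fraction of the union, and apply short moves once more to reach $\Gamma$. The final time is again $(\kappa_0,0)$-hyperbolic, so Lemma \ref{chart} gives the distortion bound. The bounds on the lengths follow from the construction.
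\end{proof}

\section{Chaotic motions}\label{sec:chaos}

The main results are consequences of the following bound, which is uniform in time.

\begin{The}\label{uniform}
There is $C$, depending only on $\rho$, such that for small $\alpha$ and large $M$ we have $\bar D_n\le C\alpha$ for every dyadic $n$.
\end{The}

We try to enlarge an interval of small deficit indefinitely. This fails only if there is a large deficit at both ends. After the first of the two, Lemma \ref{access} gives the orbit many opportunities to acquire a typical future, which makes the second unlikely. The result is an inequality quadratic in the mean deficit.

Fix a small $\eta>0$, depending only on $\rho$, and take $\alpha\ll\eta$. Let $n_1$ be a power of $2$ of size $K^B$, with $B$ large. For dyadic $n\ge n_1$ put $\ell=2^{-10}n$ and $\psi=\nu+\mathbf 1_\cE$. Consider the disjoint events
\begin{align*}
E_n&=\Big\{D(-3\ell,0)\ge\tfrac{\eta\ell}2,\quad D(0,\tfrac n2)\le2\eta n,\quad D(\tfrac n2,3n)\ge\tfrac{\eta\ell}2,\quad\sum_{|i|\le n}\psi(z_i)\le\ell\Big\},\\
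E_n'&=\Big\{D(-3\ell,0)\ge\tfrac{\eta\ell}4,\quad D(\tfrac n2,\tfrac{9n}2)\le\tfrac{\eta\ell}8\Big\}.
\end{align*}
Sums over $n$ below are over powers of $2$, and $N\geq 2n_1$ is a power of $2$.

\begin{Lem}\label{packing}
$\sum_{n_1\le n\le N}\PP(E_n')\le C\bar D_{8N}$.
\end{Lem}
\begin{proof}
Put $\theta=2^{-15}\eta$ and $b_n=\EE\min\{D(0,n)/n,\,3\theta/2\}$. On $E_n'$, the two halves of $[-7n/2,9n/2]$ have deficit per unit time at least $2\theta$ and at most $\theta$ respectively. Superadditivity and concavity give $b_{8n}-b_{4n}\ge\frac\theta4\PP(E_n')$. The sum telescopes.
\end{proof}

\begin{Lem}\label{escape}
If $\bar D_{16n}\le1/C$, then $\PP(E_n)\le C(\bar D_{16n}+\alpha)\PP(E_n')+1/n$.
\end{Lem}
\begin{proof}
Let $\eta'=\eta/C$, with $C$ large. Let $\mathcal P$ be the set where $D(0,i)\le\eta'i$ for all $i\le8n$. A greedy covering and \eqref{add} show that at most $D(0,16n)/\eta'$ of the points $z_0,\dots,z_{8n-1}$ are outside $\mathcal P$. So $\PP(\mathcal P)\ge1-C\bar D_{16n}$. Averaging over directions, we find a unit vector $v$ with $|T_{8n,0}v|\ge\|T_{8n,0}\|/K$ outside a set of probability $o(1)$, which we remove from $\mathcal P$.

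Put $\delta=C(\bar D_{16n}+\alpha)$. There are two horizontal circles outside $\cE$, with $y\in[0.2,0.3]$ and $y\in[0.7,0.8]$, on which $\mathcal P$ has length at least $1-\delta$. On a standard curve meeting one of them, the stable leaves of these points cut a set of density at least $1-2\delta$, by Remark \ref{leaves}. On this set $D(0,8n)\le C\eta'n\le\eta\ell/8$, by Lemma \ref{chart}.

Split $E_n$ according to which coordinate vector $v_0$ is more expanded by $T_{0,n/2}$. Restrict to a line in that direction. Let $O$ be the union of the open intervals of this line in which $E_n'$ has density at least $1-3\delta$. By the covering lemma, $|E_n\cap O|\le C\delta|E_n'|$.

Take a point of $E_n\setminus O$. The numbers \eqref{xi} have sum at most $3\eta n$ on $[0,n/2)$. By the maximal inequality, at least $n/20$ times $j\in[n/8,n/4]$ are $(\kappa_0,0)$-hyperbolic and have $z_j\notin\cE$. Apply Lemma \ref{access} at such a time, with the more distant of the two circles. The interval $I$ has length at most $K^{-n/10}$, and $\nu(-3\ell,0)\le\ell$. By Lemma \ref{cost}, the deficit $D(-3\ell,0)$ varies on $I$ by at most $6\alpha\ell+1$, so it stays above $\eta\ell/4$. Moreover $j+2T\le n/2$. Hence the intervals given by Lemma \ref{access} lie in $O$, up to their endpoints.

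So $I$ is porous for $E_n\setminus O$, in the sense of Lemma \ref{porous}, with $\varpi=K^{-B}$ and $2^b$ about $K^{3T}$. We can select $n/(CT)$ such times spaced by $4T$. Thus $|E_n\setminus O|\le CL\exp(-nK^{-B})$. Integrate over the lines, and take $n_1$ large enough.
\end{proof}

Call an interval \emph{fast} if its deficit is at most $\eta$ times its length. Let $\cN$ be the set of points for which at least one of the following conditions fails:
\begin{itemize}
\item[(a)] $\sum_{|i|\le r}\psi(z_i)\le\eta r$ for all $r\ge1$;
\item[(b)] $D(-n_1,n_1)\le\eta n_1$, and $\mathcal C_n$ does not occur for any $n\ge n_1$;
\item[(c)] for every dyadic $n\in[n_1,N]$, the time $0$ lies in a fast interval with length in $[n,2n)$.
\end{itemize}

\begin{Lem}\label{trapped}
If $\bar D_{16N}\le1/C$, then $\PP(\cN)\le C\alpha+C\bar D_{16N}^2$.
\end{Lem}
\begin{proof}
By the maximal inequality and Propositions \ref{canc} and \ref{poly}, (a) and (b) hold with probability $1-C\alpha$. They imply (c) for $n=n_1$. Suppose that they hold, and that (c) holds for $n$ but not for $2n$. Let $[a,b]\ni0$ be a longest fast interval of length less than $2n$. Neither $[a-\ell,b]$ nor $[a,b+\ell]$ is fast.

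We claim that $D(b-\ell,b+\ell)\ge\eta\ell/2$. Suppose not. By \eqref{add}, $(a|b-\ell)_b\ge\ell-2\eta n\ge\ell/2$. Then \eqref{gromov} gives $(a|b+\ell)_b\le(b-\ell|b+\ell)_b+1$. Hence
\[
D(a,b+\ell)\le D(a,b)+D(b-\ell,b+\ell)+2,
\]
and $[a,b+\ell]$ would be fast. In the same way $D(a-\ell,a+\ell)\ge\eta\ell/2$.

If $i$ is the multiple of $\ell$ in $[a+\ell,a+2\ell)$, it follows that $z_i\in E_n$. There are at most $C$ possible values of $i$. So $\PP(\cN)\le C\alpha+C\sum\PP(E_n)$, and Lemmas \ref{packing} and \ref{escape} apply.
\end{proof}

\begin{Lem}\label{cut}
$\bar D_N\le C\alpha+C\,\PP(\cN)$.
\end{Lem}
\begin{proof}
Call $z$ a \emph{cut point} if, for every $r\ge1$, at most $\eta r$ of the points $z_i$, $|i|\le r$, lie in $\cN$. Then $z\notin\cN$. By the maximal inequality, cut points have probability at least $1-C\,\PP(\cN)$.

Let $z$ be a cut point and let $n\in[n_1,N]$ be dyadic. If $0\le i\le n$ and $z_i\notin\cN$, then (c) gives $D(0,i)\le2\eta n$ or $D(i,n)\le2\eta n$. Let $i\le n$ be the last time with $D(0,i)\le2\eta n$. Let $i'$ be the next time in $[0,n]$ with $z_{i'}\notin\cN$, or $n$ if there is none. The intervals $[0,i]$, $[i,i']$, $[i',n]$ all have deficit at most $4\eta n$. By Corollary \ref{join}, $D(0,n)\le n/4$ if $\eta$ is small.

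By \eqref{add}, $(n|b)_0\ge n/2$ for $n\le b\le2n\le N$. Descending through the dyadic scales with \eqref{gromov}, we get $(n_1|b)_0\ge n_1/2-1$ for all $b\in[n_1,N]$. The same holds in negative time. Since $(-n_1|n_1)_0\le\eta n_1$, two more applications of \eqref{gromov} give
\[
2(a|b)_0\le2(-n_1|n_1)_0+4\le D(-n_1,n_1)+4\qquad(n_1\le-a,\,b\le N).
\]

Now take any orbit. Split $[0,N]$ at the multiples $i$ of $n_1$ for which $z_i$ is a cut point, and apply \eqref{add} at each of them. On pieces longer than $n_1$ we bound the deficit by the length plus twice the cost. Their total length is at most $2n_1$ times the number of unused multiples. Taking expectations,
\[
\bar D_N\le\bar D_{n_1}+2\bar D_{2n_1}+4/n_1+2\EE\nu+C\,\PP(\cN).
\]
Proposition \ref{poly} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
By Lemmas \ref{trapped} and \ref{cut} there is $C_3$, depending only on $\rho$, such that
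\[
\bar D_N\le C_3\alpha+C_3\bar D_{16N}^2\qquad\text{whenever }\bar D_{16N}\le1/C_3 .
\]
By Proposition \ref{poly} we may assume $\bar D_{n_1}\le C_3\alpha$. Suppose that $\bar D_{N/2}\le2C_3\alpha$. Five applications of Corollary \ref{join} give $\bar D_{16N}\le C\alpha$. Then $\bar D_N\le C_3\alpha+C\alpha^2\le2C_3\alpha$ for small $\alpha$. The theorem follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
The curve and the region $X_c=X$ are given by Proposition \ref{barrier}. We first check the hypotheses of Theorem \ref{pesin} for $P_c$, in the coordinates $(t,w)$. Let $\Sigma$ consist of the boundary of $X_c$ and the bounces whose flight has a tangency with the wall. Off $\Sigma$, $P_c$ is an analytic diffeomorphism onto its image. Since $R$ is analytic and flight times are bounded, $\Sigma$ and the graph of $P_c$ are bounded subanalytic sets. By the proof of Lemma \ref{cost}, $\Sigma$ has measure zero. So it has dimension at most one, and its $\delta$-neighbourhood has measure $O(\delta)$. By the \L ojasiewicz inequality \cite{bim}, the first two derivatives of $P_c$ are bounded by a negative power of the distance from $\Sigma$. The same holds for $P_c^{-1}$ and its singular set. Thus $h_{\mathbf m_c}(P_c)=\EE\lambda$.

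The exponents of $F$ and $P_c$ exist almost everywhere, and they agree by recurrence. By \eqref{basic}, Fatou's lemma and Theorem \ref{uniform},
\[
\EE\,|\lambda/\log K-1|\le C\alpha .
\]
Since $\log K=\log k+O(1)$, both claims follow if $\alpha\ll\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Apply Theorem \ref{Main2} with $\eps=1/400$. Let $Z$ be the set of bounces with $c\in\mathcal I_M$ whose whole orbit satisfies $w\le c/M$. It is measurable, bounded and invariant. For each $c$, the set $X_c$ is an invariant part of the reduced fibre of $Z$, of relative measure at least $1/2$. On each level of $c$, the map $P_c$ is a smooth factor of the billiard map. So the top exponent of the billiard map is at least $\lambda$, and by Fubini's theorem it is positive on a set of positive Liouville measure. The entropy on $Z$ is the average of the entropies on its fibres, each of which is at least $\frac12h_{\mathbf m_c}(P_c)>0$.
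\end{proof}

\appendix
\section{Some classical results}\label{app}

\begin{The}[Moser, see \cite{sm}]\label{moser}
Fix a complex neighbourhood of $\TT\times[1,2]$. There is $\delta>0$ such that the following holds for every $a\in\RR$. If a real-analytic map is $\delta$-close on this neighbourhood to $(q,Y)\mapsto(q+a-Y^2/2,Y)$, and every homotopically non-trivial curve meets its image, then the map has an analytic invariant graph in $\TT\times(1,2)$.
\end{The}

\begin{The}[Pesin's formula with singularities, \cite{ks}]\label{pesin}
Let $\Sigma$ be a closed subset of a compact surface, containing the boundary. Let $P$ be a $C^2$ diffeomorphism from the complement of $\Sigma$ onto its image, preserving an absolutely continuous probability measure. Suppose that $\log^+\|DP^{\pm1}\|$ are integrable, that the $\delta$-neighbourhood of $\Sigma$ has measure $O(\delta^a)$, and that $\|DP\|+\|D^2P\|=O(\operatorname{dist}(\cdot,\Sigma)^{-b})$, for some $a,b>0$. Then the metric entropy is the integral of the sum of the positive Lyapunov exponents.
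\end{The}

\begin{The}[Remez, see \cite{be}]\label{remez}
Let a polynomial of degree $d$ be bounded by $1$ on a subset of relative measure $\omega$ of an interval $I$. On $I$ it is bounded by $T_d(2/\omega-1)$, where $T_d$ is the Chebyshev polynomial. This number is at most $(4/\omega)^d$, and at most $\exp(Cd\sqrt{1-\omega})$ if $\omega\ge1/2$. On the disc with diameter $I$ the bound increases by a factor at most $3^d$.
\end{The}

\begin{The}[Gromov, see {\cite[Chapter 2]{gh}}]\label{trees}
A set of $n\ge2$ points with a pseudodistance $g$ satisfying \eqref{gromov} can be mapped to a metric tree so that all distances lie between $g-C\log n$ and $g$.
\end{The}

By the \emph{maximal inequality} we mean the following two facts. For a finite sequence $\xi_i\ge0$, the intervals on which the average exceeds $\kappa$ cover at most $C\sum\xi_i/\kappa$ points. For $\psi\ge0$ and a probability preserving map, $\PP(\sup_{r\ge1}r^{-1}\sum_{|i|\le r}\psi(z_i)>\kappa)\le C\,\EE\psi/\kappa$. The \emph{covering lemma} says that a finite family of intervals has a subfamily with the same union which covers no point more than twice.

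The last tool is a form of the mean porosity estimate of \cite{kr}.

\begin{Lem}\label{porous}
Let $E\subset[0,1)$, let $b\ge1$ be an integer and let $0<\varpi<1$. Call a dyadic interval \emph{porous} if at least a fraction $\varpi$ of its $2^b$ equal parts miss $E$. Suppose that every point of $E$ lies in $N$ porous subintervals of $[0,1)$ whose generations differ pairwise by at least $b$. Then $|E|\le(1-\varpi)^N$.
\end{Lem}
\begin{proof}
Divide each maximal porous interval into $2^b$ parts. The parts meeting $E$ cover it and have total length at most $1-\varpi$. In each of them the hypothesis holds, after rescaling, with $N-1$ in place of $N$.
\end{proof}

\end{document}
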